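# Sampling the Viana–Bray spin glass up to the spin-glass threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model with independent ±β couplings on G(n,d/n), whose spin-glass threshold is d tanh²β = 1. For every γ<1 and all large d, we prove that Glauber dynamics mixes from the worst start in n^{1+o(1)} steps when β ≤ γ/√d. The best previous constant was 1/4. For every d>1 and every β with d tanh²β<1, we prove that Glauber dynamics with a constant number of temperature changes samples the model in n^{1+o(1)} steps.

## 1. Introduction

Fix $d>1$. Let $G=(V,E)\sim G(n,d/n)$, give the edges independent uniform signs $\sigma_{ij}$, and put
$$\mu(x)=\mu_\beta(x)\propto\exp\Big(\beta\sum_{ij\in E}\sigma_{ij}x_ix_j\Big),\qquad x\in\{\pm1\}^V .$$
A step of Glauber dynamics resamples a uniformly chosen spin from its conditional law.

### Previous results

Liu, Mohanty, Rajaraman and Wu [LMRW] proved mixing in $n^{1+o(1)}$ steps for $\beta\le(3-\sqrt8-o_d(1))/\sqrt d$. They conjectured polynomial mixing whenever $d\tanh^2\beta<1$. The best range known to us is due to Efthymiou and Zampetakis [EZ], who obtain $n^{1+O(1/\sqrt d)}$ steps for large $d$ and $\beta\le 1/(4\sqrt d)$. They single out the removal of the factor 4 as a major open problem.

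On random regular graphs, Anari, Koehler and Vuong [AKV] reached $0.295/\sqrt{d-1}$. For the dense Sherrington–Kirkpatrick (SK) model, Wang [W] reached $\beta<1/2$, and Boban, Li and Oveis Gharan [BLO] went slightly further. The full SK range $\beta<1$ is covered by the spectral gap theorem of OpenAI [O] and the annealing results of [DHMR, HLY]. Those results concern Gaussian couplings on the complete graph.

### New results

**Theorem 1.** For every $\gamma<1$ there is $d_0$ such that the following holds. For fixed $d\ge d_0$ and $\beta\geq 0$ with $\sqrt d\tanh\beta\le\gamma$, with high probability Glauber dynamics for $\mu_\beta$ has worst-start mixing time $n^{1+o(1)}$.

Write $D$ for relative entropy, and set
$$\mathcal I(\nu)=\sum_i\mathbb E_\nu\, D\big(\nu(x_i\in\cdot\mid x_{-i})\,\|\,\mu(x_i\in\cdot\mid x_{-i})\big).$$

**Theorem 2.** For every $d>1$ and $\gamma<1$ there is $c>0$ such that the following holds. Fix $\beta\geq 0$ with $\sqrt d\tanh\beta\le\gamma$, and fix $\varepsilon>0$. With high probability, every law $\nu$ satisfies
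$$D(\nu\|\mu)\le n^\varepsilon\,\mathcal I(\nu)+e^{-cn}\|\nu/\mu\|_\infty. \tag{1}$$
Consequently, with high probability, each of the following comes within total variation distance $o(1)$ of $\mu_\beta$ in $n^{1+o(1)}$ steps:

* (a) Glauber dynamics from any initial law with $D(\nu\|\mu)=o(n)$;
* (b) Glauber dynamics from the uniform law, with the inverse temperature raised from $0$ to $\beta$ in a constant number of equal increments.

Theorem 1 proves the conjectured fast mixing with the asymptotically sharp constant. Theorem 2(b) samples up to the exact threshold at every degree. We do not prove worst-start mixing up to the exact threshold at fixed $d$. Unlike [LMRW, EZ], we do not treat arbitrary external fields.

### Outline and attribution

Sections 2–5 show that belief propagation (BP) is stable under random pinning of spins, except with exponentially small probability. Section 6 deduces Theorem 2. Sections 7–8 show that, for large $d$, the dynamics reaches relative entropy $o(n)$ from any start.

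We use several ideas from earlier work.

* The treatment of high degrees adapts the near-forest decomposition and walk count of [LMRW].
* Lemma 6 detects outlying eigenvalues by a first moment, in the spirit of Guionnet–Husson [GH] and Backhausz–Szegedy [BS]. It uses the rewiring of Bordenave–Caputo [BC].
* Section 6 uses pinning and shattering as in [CLV]. Weak functional inequalities were applied to annealing in [HMRW].
* Starting a field recursion at a Gibbs sample appears in [O]. So does the local-volume method of Lemma 12, and we do not claim that lemma as new.
* Section 8 combines local stationarity [LMRRW] with the random-order entropy formula of [AP].

### Conventions

Fix $d>1$ and $\gamma\in(0,1)$. Put $t=\gamma/\sqrt d$ and assume $\hat t:=\tanh\beta\le t$. Fix $\kappa=\kappa(\gamma)>1$ with $\kappa^6\gamma<1$, and put $\rho=\kappa^4\gamma$.

We write $N_r(v)$ for the ball of radius $r$ and $e(A)$ for the number of edges inside $A$. Unmarked norms are Euclidean or operator norms. Constants $C$ do not depend on $n$, and $\tilde O$ hides powers of $\log n$. "W.h.p." refers to $n\to\infty$ with all other parameters fixed. We use local convergence of $G$ to the Poisson Galton–Watson tree freely.

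## 2. Geometry of the graph

The probability that some $k$-set spans at least $ak$ edges is at most $[(en/k)(edk/2an)^a]^k$. This bound and the usual first-moment count of short cycles give the following w.h.p., for each fixed $\varepsilon\in(0,1]$.

* **(G1)** $e(A)\le C|A|$ for all $A$. Also $e(A)\le(1+\varepsilon)|A|$ if $|A|\le(4d)^{-2/\varepsilon}n$.
* **(G2)** If $d\ge d_0(\varepsilon)$, then $e(A)\le\varepsilon d|A|$ whenever $|A|\le\varepsilon n/10$.
* **(G3)** Let $k_*=\lfloor c_0\log n/\log 2d\rfloor$, with $c_0$ a small absolute constant. Every ball of radius $k_*+1$ contains at most one cycle. The union of those balls that are not trees has at most $\sqrt n$ vertices.

Define
$$g(v)=\max_{u,\,r\ge0}\ |N_r(u)|\,(\kappa d)^{-r}\kappa^{-r-\operatorname{dist}(u,v)}.$$
Then $g\ge1$, its values at adjacent vertices differ by a factor at most $\kappa$, and $\deg v\le\kappa^2d\,g(v)$.

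**Lemma 3.** The following hold w.h.p.

* (a) $g_{\max}:=\max g=o(\log n)$. For each $\varepsilon>0$, every connected $A$ has $\sum_{v\in A}\deg v\le C_\varepsilon|A|+\varepsilon\log n$.
* (b) For some $M_0=O_\gamma(\log2d)$, every component of the subgraph induced by $\{g>M_0\}$ has at most one cycle.
* (c) $\sum_vg(v)^3\le Cn$. For each $\varepsilon>0$, at all but $\varepsilon n$ vertices the maximum defining $g$ is attained with $r+\operatorname{dist}(u,v)\le C_\varepsilon$.

*Proof.* Let $Z_r$ be the generation sizes of a branching process with $\mathrm{Bin}(n,d/n)$ offspring. Put $\psi_k(s)=\log\mathbb E\exp(s\sum_{r\le k}Z_r(\kappa d)^{-r})$. Then
$$\psi_{k+1}(s)\le s+d\big(e^{\psi_k(s/\kappa d)}-1\big).$$
Induction gives $\psi_k(s)\le s/(1-\kappa^{-1/2})$ for $s\le s_0(\kappa)$. Finitely many more uses of the recursion give, for every $s$, a finite bound $\psi(s)$ uniform in $k$ and $n$.

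Put $\Gamma(A)=\sum_v(\kappa d)^{-\operatorname{dist}(v,A)}$. Conditionally on the presence of a given tree on $A$, breadth-first search gives $\mathbb Ee^{s\Gamma(A)}\le e^{\psi(s)|A|}$. The expected number of $k$-vertex subtrees is at most $n(ed)^k$. So for fixed $s$, w.h.p. every connected $A$ satisfies
$$s\Gamma(A)\le(\psi(s)+2+\log d)|A|+2\log n. \tag{2}$$

(a) Take $s$ large. Use $g_{\max}\le\max_u\Gamma(\{u\})$ and $\sum_{v\in A}\deg v\le2e(N_1(A))\le C\Gamma(A)$.

(b) For each $v$ in a component, choose a maximizer $(u_v,r_v)$ and put $s_v=r_v+\operatorname{dist}(u_v,v)$. Choose greedily, by decreasing radius, disjoint balls $N_{s_v}(v)$ whose doubles cover the component. Any two vertices of the component are joined by a chain of distinct doubled balls in which consecutive balls meet or are adjacent.

Let $L=\sum(s_v+1)$ over the chain. The two vertices are at distance at most $4L$, and some connected $A$ with $|A|\le5L$ contains all the $u_v$ of the chain. By disjointness, $\Gamma(A)\ge M_0\sum\kappa^{s_v}\ge c_\kappa M_0L$. If $M_0$ is a large multiple of $\log 2d$, then (2) with $s=s_0$ forces $4L\le k_*$. Now apply (G3).

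(c) For $y\ge1$, the probability that some term of $g(v)$ with radius $r$ and $\operatorname{dist}(u,v)=a$ exceeds $y$ is at most $d^a\exp(\psi(1)(a+1)-y\kappa^{a+r})$. So $g(v)$ has bounded moments. Restricting the maximum to $a+r\le k$ changes it with probability tending to zero as $k\to\infty$, uniformly in $n$. Local convergence finishes the proof. ∎

For a directed edge $e=(i\to j)\in\vec E$, put $g(e)=g(i)$. We also view $g$ as a diagonal matrix, and define
$$\|X\|_+=\|g^{1/2}Xg^{1/2}\|,\qquad \|X\|_-=\|g^{-1/2}Xg^{-1/2}\|.$$
The nonbacktracking matrix is given by $(Ha)_{i\to j}=\sum_{l\sim i,\,l\ne j}a_{l\to i}$. If $a$ has bounded entries, Lemma 3(c) and Cauchy–Schwarz give
$$\|Ha\|_1+\|g^{1/2}a\|^2\le C\sqrt{n\|a\|_1}. \tag{3}$$

## 3. Products of nonbacktracking matrices

A *weight* is a vector $w\in[-t,t]^{\vec E}$. Write $B_w=\operatorname{diag}(w)H$ and
$$\zeta_r=\kappa^3d\,(r+2)(\kappa^{3/2}\gamma)^r .$$
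This section is deterministic on the events of Section 2.

**Lemma 4.** Let $H_F$ be the nonbacktracking matrix of a subgraph $F$. If every component of $F$ has at most one cycle, then $t^r\|H_F^r\|_-\le\zeta_r$. If instead $F$ has at most $(4d)^{-4(r+1)}n$ vertices, then $t^r\|H_F^r\|_-\le2\zeta_r$.

*Proof.* In the first case, orient $F$ so that each vertex has at most one outgoing edge, leading to its parent. A nonbacktracking walk $e_0,\dots,e_r$ takes $a$ steps to parents, reaches an apex $o$, and then takes $b=r+1-a$ steps to children.

For fixed $a$, each of $e_0$ and $e_r$ determines $o$, and together they determine the walk. These walks therefore form a 0/1 matrix with one block for each $o$. Put $a'=\max(a,1)$ and $b'=\max(b,1)$. For each column $e_0$ of a block, the number of columns is at most $|N_{a'}(o)|\le g(e_0)(\kappa^3d)^{a'}$. The rows satisfy the same bound with $e_r$ and $b'$. So the weighted block has Frobenius norm at most $(\kappa^3d)^{(r+2)/2}$. Sum over the $r+2$ values of $a$.

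In the second case, apply (G1) with $\varepsilon=1/(2r+2)$. By Hall's theorem, the edge–vertex incidence graph of $F$ has a fractional matching that gives each edge mass $1/(1+\varepsilon)$. This is a mixture of integral matchings, and each of those selects a subgraph $F'$ of the first kind. A given walk lies in $F'$ with probability at least $1/2$. Hence $H_F^r\le2\,\mathbb EH_{F'}^r$ entrywise. ∎

For a block length $R$, put $M=M_0\kappa^{R+1}$ and $\lambda=2M\zeta_R$. Let $P$ be the coordinate projection onto $\{e:g(e)\le M\}$. There is $R_0=O_\gamma(\log2d)$ such that
$$50M\lambda\le\rho^R\le1/4\qquad\text{for all }R\ge R_0. \tag{4}$$
A *block* is a product $X=B_{w_R}\cdots B_{w_1}$, and its *heavy part* is $X^{\rm hv}=X-PXP$. Call a weight $w$ **$R$-stable** if $\|PB_w^RP\|_+\le1/8$.

**Lemma 5.** Let $R\ge R_0$. There is $\eta_R\ge\exp(-C_\gamma R(R+\log d))$ with the following properties.

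* (a) If $\|w_j-w\|_1\le\eta_Rn$ for all $j$, then $\|P(B_{w_R}\cdots B_{w_1}-B_w^R)P\|_+\le3M\lambda$.
* (b) If the $X_i$ are blocks, $\|Y_i\|_+\le a$, and $a\ge\zeta_R$, then $\|\prod_{i\le j}(X_i^{\rm hv}+Y_i)\|_-\le(2a)^j$.
* (c) If $w$ is $R$-stable and $\|w_j-w\|_1\le\eta_Rn$ for all $j$, then $\|B_{w_r}\cdots B_{w_1}\|_-\le C\,2^{-r/R}$ for all $r$. Here $C=C(d,\gamma,R)$.

*Proof.* (a) The walks involved meet only vertices of degree at most $\Delta=\kappa^{R+3}dM$. At most $R\sqrt{\eta_R}\,n$ edges have $|w_{j,e}-w_e|>\sqrt{\eta_R}$ for some $j$. Walks through those edges occupy at most $2R\sqrt{\eta_R}\Delta^{R+1}n$ vertices. For small $\eta_R$, Lemma 4 bounds their contribution to each of the two products by $\lambda$ in operator norm.

The other walks contribute at most $R\sqrt{\eta_R}\Delta^R$ to the difference, which is at most $\lambda$ for small $\eta_R$. Both requirements allow the stated size of $\eta_R$. Passing to $\|\cdot\|_+$ costs a factor $M$.

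(b) Expand into $2^j$ terms. Every walk counted by a heavy part lies in $\{g>M_0\}$. By Lemmas 3(b) and 4, a run of $s$ heavy parts has $\|\cdot\|_-\le\zeta_{sR}\le\zeta_R^s$. An empty run has $\|I\|_-\le1$. Each term alternates such runs with factors $Y_i$, and the powers of $g$ cancel between consecutive factors.

(c) Apply (a) and (b) with $a=1/4$ to the complete blocks. Split a final incomplete block as $X'P+X'(I-P)$. The first part satisfies $\|g^{-1/2}X'Pg^{1/2}\|\le C$. The second extends the last heavy run. ∎

## 4. Local weights: all outliers are local

Give the vertices and the edges i.i.d. marks from finite sets. As auxiliary randomness, label the two ends of each edge "first" and "second" at random, and order the edge-ends at each vertex at random. In this section $e_1,e_2$ denote the first and second endpoints of $e$.

The *$k$-type* of a vertex or edge is the decorated tree of nonbacktracking walks of length at most $k$ leaving it. At a vertex of degree more than $k$, we record only that fact and stop the walk. There are finitely many types, and each possible type has a positive limiting frequency.

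A quantity is *local* if it is a fixed function of the $k$-type for some $k$. For a directed edge it may also depend on the direction. A quantity determined by a ball of fixed radius agrees w.h.p. with a local one at all but $\varepsilon n$ places, for any $\varepsilon>0$.

We will use the following fact: **permuting the second ends among edges of the same $k$-type preserves all $k$-types.** Indeed, by induction on $r\le k$, the depth-$r$ tree behind each edge-end is unchanged.

**Lemma 6.** Let $Q$ be a symmetric matrix on $(\mathbb R^p)^V$ with local blocks. Suppose its off-diagonal blocks vanish outside the set $E'$ of edges whose endpoints both have degree at most $\Delta$. Suppose there is $c>0$ such that, for each fixed $s$, w.h.p. $Q\succeq c$ on all vectors supported on $s$ vertices.

Then for all $K,\varepsilon>0$ there is $k$ such that w.h.p. $\langle a,Qa\rangle\ge-\varepsilon n$ for every $a$ satisfying
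$$\|a\|_\infty\le K,\qquad \sum_{e\in\mathfrak c}a_{e_1}=0\quad\text{for each $k$-type class }\mathfrak c\subseteq E'.$$

*Proof.* **A Gaussian field.** Let $\|Q\|\le C_0$, and assume $c\le1\le C_0$. Fix a smooth positive function on $[-C_0,C_0]$ equal to $1/x$ on $[c/2,C_0]$. Approximate it within $\varepsilon_1$ in $C^1$ by a polynomial $f$. Constants in $O(\cdot)$ below do not depend on $\varepsilon_1$, $f$ or $k$.

The matrix $\Sigma=f(Q)$ is uniformly positive definite. Let $\Sigma_v,\Sigma_e$ be its principal blocks on a vertex and on the two endpoints of an edge. With $d'_v$ the degree in $E'$, put
$$\tilde Q=\sum_{e\in E'}\Sigma_e^{-1}-\sum_v(d'_v-1)\Sigma_v^{-1},\qquad
\mathcal D=\sum_{e\in E'}\log\det\Sigma_e-\sum_v(d'_v-1)\log\det\Sigma_v .$$
We claim that
$$\tilde Q=Q+O(\varepsilon_1)\ \text{ entrywise outside $o(n)$ rows},\qquad \mathcal D=\log\det\Sigma+O(\varepsilon_1n). \tag{5}$$

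Consider a large ball that is a tree. The restriction $Q^\circ$ of $Q$ to it has spectrum in $[c,C_0]$. Near its centre, $f(Q)$ agrees with $f(Q^\circ)=(Q^\circ)^{-1}+O(\varepsilon_1)$. The Gaussian with precision $Q^\circ$ is Markov on a forest. Its density is therefore the product of its edge marginals divided by its vertex marginals to the powers $d'_v-1$. This proves the first claim. Comparing spectral moments with these restrictions also shows that all but $o(n)$ eigenvalues of $Q$ are at least $c/2$.

The same statements hold uniformly for $Q_s=(1-s)I+sQ$, $0\le s\le1$. Put $\dot\Sigma_s=f'(Q_s)(Q-I)$. The $s$-derivatives of $\mathcal D$ and $\log\det\Sigma$ are $\operatorname{tr}(\tilde Q_s\dot\Sigma_s)$ and $\operatorname{tr}(f(Q_s)^{-1}\dot\Sigma_s)$. Both equal $\operatorname{tr}(Q_s\dot\Sigma_s)+O(\varepsilon_1n)$. The two quantities agree at $s=0$, so (5) follows.

Choose $k$ so that, away from short cycles, $\Sigma_v$ and $\Sigma_e$ are functions of the $k$-type. Let $\varphi_v,\varphi_e$ be the centred Gaussian densities with these type-dependent covariances. Put $\ell_e=\log(\varphi_e/\varphi_{e_1}\varphi_{e_2})$ and $\varphi=\bigotimes_v\varphi_v$. For $\nu=N(\alpha a,\Sigma)$ with $0<\alpha\le1/K$, (5) and $\operatorname{tr}(Q\Sigma)=np+O(\varepsilon_1n)$ give
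$$\mathbb E_\nu\sum_{e\in E'}\ell_e-D(\nu\|\varphi)=-\tfrac12\alpha^2\langle a,Qa\rangle+O(\varepsilon_1n). \tag{6}$$

**A first moment.** For each class $\mathfrak c$, of size $n_{\mathfrak c}$, let $\hat\ell_{\mathfrak c}$ be a step function on a finite product partition of $\mathbb R^p\times\mathbb R^p$. Define
$$\Xi(Y)=\sum_{\mathfrak c}\Big[\sum_{e\in\mathfrak c}\hat\ell_{\mathfrak c}(Y_{e_1},Y_{e_2})-n_{\mathfrak c}\log\Big(n_{\mathfrak c}^{-2}\sum_{e,e'\in\mathfrak c}e^{\hat\ell_{\mathfrak c}(Y_{e_1},Y_{e'_2})}\Big)\Big].$$
For fixed $Y$, the average of $e^{\Xi(Y)}$ over permutations of second ends within classes is at most $n^{O(1)}$. To see this, draw $n_{\mathfrak c}$ independent pairs of cells from the product of the two empirical cell distributions. Under this law the corresponding factor has mean one. Both empirical distributions are reproduced exactly with probability at least $n^{-O(1)}$. Conditionally on that event, the pairing is uniform.

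Given $|E|=m\le dn$, the graph $G$ is a multigraph with $2m$ independent uniform endpoints, conditioned to be simple. That conditioning has probability bounded below. The permutations preserve the law of the decorated multigraph and preserve $\varphi$. Markov's inequality therefore gives $\log\int e^\Xi\varphi\le o(n)$ w.h.p. This event does not depend on $a$. On it, the Gibbs variational inequality gives
$$\mathbb E_\nu\Xi\le D(\nu\|\varphi)+o(n).$$

**Comparison.** Under $\nu$ the field has finite range of dependence in a bounded-degree graph. So its empirical cell frequencies concentrate, uniformly in $a$. Now let $\hat\ell_{\mathfrak c}\to\ell_{\mathfrak c}$ pointwise, with $|\hat\ell|\le|\ell|+1$ and $\hat\ell\le\ell_++1$. The relevant Gaussian integrals converge uniformly over bounded shifts. Moreover,
$$\iint e^{\ell_e}\,dN(b,\Sigma_{e_1})\,dN(b',\Sigma_{e_2})=e^{\langle b,\Gamma_{\mathfrak c}b'\rangle},\qquad \Gamma_{\mathfrak c}=\Sigma_{e_1}^{-1}\Sigma_{e_1e_2}\Sigma_{e_2}^{-1}=O(1).$$
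Combining these facts with (6),
$$-\tfrac12\alpha^2\langle a,Qa\rangle\le\sum_{\mathfrak c}n_{\mathfrak c}\log\Big(n_{\mathfrak c}^{-2}\sum_{e,e'\in\mathfrak c}e^{\alpha^2\langle a_{e_1},\Gamma_{\mathfrak c}a_{e'_2}\rangle}\Big)+O(\varepsilon_1n).$$
The terms of order $\alpha^2$ on the right vanish by the hypothesis on $a$. So the right side is $O(\alpha^4K^4+\varepsilon_1)n$. Take $\alpha$ small and $\varepsilon_1=\alpha^4$. ∎

A *local kernel* is a matrix $\mathcal K=n^{-1}\sum_{s}f_s(f'_s)^\top$, where the sum has a fixed finite number of terms and $f_s,f_s'\in\mathbb R^{\vec E}$ are local.

**Proposition 7.** For $R\ge R_0$ and every local weight $w$, there is a local kernel $\mathcal K$ such that w.h.p. $\|PB_w^RP-\mathcal K\|_+\le7M\lambda$.

*Proof.* Define $g'(v)$ like $g(v)$, but in the tree of nonbacktracking walks from $v$ and with $r,\operatorname{dist}(u,v)\le R+1$. Let $P'$ project onto $\{e:g'(e)\le M\}$. This set is local, and it contains all but $o(n)$ edges of $\{g\le M\}$.

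Put $X=P'B_w^RP'$. Its walks stay in $E'$ for a suitable constant $\Delta$, so in this proof we restrict $B_w$ to $E'$. For walks of this length, the proof of Lemma 4 applies with $g'$ in place of $g$. Hence there is $\delta>0$ such that $\|X\phi\|\le\lambda\|\phi\|$ whenever $|\operatorname{supp}\phi|\le\delta n$.

Consider vectors $\phi^0,\dots,\phi^R$ on the directed edges of $E'$. Put $\xi^1=\phi^1-B_wP'\phi^0$ and $\xi^r=\phi^r-B_w\phi^{r-1}$ for $r\geq2$. Define the quadratic form
$$Q=4\lambda^2\|\phi^0\|^2-\|P'\phi^R\|^2+C_1\sum_{r=1}^R\|\xi^r\|^2 .$$
Store the variables $\phi^r_{l\to v}$ at $v$, and pad with uncoupled variables of coefficient 1. Then $Q$ has the structure required in Lemma 6. For small supports we have $\|P'\phi^R\|^2\le2\lambda^2\|\phi^0\|^2+C\sum\|\xi^r\|^2$. So the positivity hypothesis holds if $C_1$ is large.

Apply Lemma 6 with $\varepsilon=5\lambda^2$ to trajectories with all $\xi^r=0$. Each centring condition then says that $\phi^0$ is orthogonal to a local vector. Thus for each $K$ there is a projection $\mathsf E$, which averages over the type classes of some depth, such that w.h.p.
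$$\mathsf E\phi=0,\quad\|\phi\|^2\le n,\quad\|\phi\|_\infty\le2K\quad\Longrightarrow\quad\|X\phi\|\le3\lambda\sqrt n. \tag{7}$$

Take $K_j=2^j\delta^{-1/2}$ and $K=K_J$. Let $\phi$ be any vector with $\mathsf E\phi=0$ and $\|\phi\|^2=n$. Since $\sum_{j\le J}K_j\|\phi\mathbf 1_{|\phi|>K_j}\|_1\le2n$, some term is at most $2n/J$. Split $\phi=\phi'+\phi''$ into its entries below and above that level. Then
$$\phi=(I-\mathsf E)\phi'+\phi''-\mathsf E\phi''.$$
The first term is covered by (7). The second has support of size at most $\delta n$. The third satisfies $\|\mathsf E\phi''\|^2\le\|\mathsf E\phi'\|_\infty\|\phi''\|_1\le2n/J$. Since $\|X\|\le\Delta^R$, a large $J$ gives $\|X-X\mathsf E\|\le5\lambda$.

By Lemma 4, $PXP$ differs from the original $PB_w^RP$ by at most $\lambda$ in norm. So $PX\mathsf EP$ approximates $PB_w^RP$ within $6M\lambda$ in $\|\cdot\|_+$. Replacing class frequencies by their limits makes $X\mathsf E$ a local kernel. Finally, by Lemma 3(c) and (3), replacing the two outer factors $P$ by good local approximations costs arbitrarily little in $\|\cdot\|_+$. ∎

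## 5. Stability of belief propagation

Let $h\in[-\infty,\infty]^V$ be fields, where an infinite field pins a spin. For $e=(i\to j)$ put
$$F_e(y)=\operatorname{artanh}(\sigma_e\hat t\tanh y),\qquad\Phi(u)_e=F_e(h_i+(Hu)_e),\qquad w(u)_e=F_e'(h_i+(Hu)_e).$$
Then $w(u)$ is a weight, and $B_{w(u)}$ is the Jacobian of $\Phi$. We use two trajectories:
$$\bar u^r=\Phi^r(0),\qquad u^r=u^r(x)=\Phi^r(u^0),\quad\text{where }u^0_{i\to j}=\beta\sigma_{ij}x_i .$$
If $N_{r+1}(i)$ is a tree, then in the Ising model with fields $h$,
$$\mathbb E[x_i\mid x_{V\setminus N_r(i)}]=\tanh\Big(h_i+\sum_{j\sim i}u^r_{j\to i}(x)\Big). \tag{8}$$

In the *planted law* given $G$, the vector $x$ is uniform, and the signs $\tau_{ij}=\sigma_{ij}x_ix_j$ are i.i.d. with mean $\hat t$, independently of $x$. The conditional law of $x$ given $\sigma$ is then $\mu$. Let $\mathbb P_{\beta,p}$ also reveal a set $S$, containing each vertex independently with probability $p$. We put $h_i=x_i\cdot\infty$ on $S$ and $h_i=0$ elsewhere.

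The *gauge change* $\sigma_{ij}\mapsto x_ix_j\sigma_{ij}$, $h_i\mapsto x_ih_i$, $u_{i\to j}\mapsto x_ju_{i\to j}$ commutes with BP. It conjugates the Jacobians by a diagonal sign matrix. For norm estimates we may therefore take $x\equiv1$, with i.i.d. marks $(\tau,S)$.

**Lemma 8.** Consider such an Ising model on a finite rooted tree, with arbitrary fields and $Z_r$ vertices at depth $r$. The mutual information between the root spin and the spins at depth $r$ is at most $t^{2r}Z_r$.

*Proof.* We use the standard argument of Evans and Schulman. Under every input law, the channel from a child's spin to its parent's spin has squared correlation at most $t^2$. Its contraction coefficient for relative entropy equals the one for $\chi^2$ [AG], so it is at most $t^2$. Let $L_j$ be the set of depth-$r$ vertices below a child $j$ of the root $o$. Conditional independence gives
$$I(x_o;x_{\cup L_j})\le\sum_jI(x_o;x_{L_j})\le t^2\sum_jI(x_j;x_{L_j}).$$
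Now induct on the depth. ∎

On the planted Galton–Watson tree, $\bar u^r_e$ converges by martingale convergence. The limit satisfies the BP equations and depends only on $e$ and the subtree behind it. Also $u^r_e-\bar u^r_e\to0$ in probability, by Lemma 8, Pinsker's inequality and $dt^2<1$.

**Lemma 9.**

* (a) For uniform signs, the weight $w_e=\sigma_e\hat t$ is w.h.p. $R_0$-stable.
* (b) For each $(\beta,p)$ there is $R\ge R_0$ such that, for every large fixed $k$, the weight $w(\bar u^k)$ is w.h.p. $R$-stable under $\mathbb P_{\beta,p}$.

*Proof.* (a) Let $a,b$ be top unit singular vectors of $g^{1/2}PB_w^{R_0}Pg^{1/2}$. Apply a gauge change by an independent uniform $x$. The new signs $\sigma^x$ have the same law as $\sigma$, so Proposition 7 applies to them.

For local $f$, consider $\sum_{i\to j}g(i)^{1/2}b_{i\to j}\,x_j\,f_{i\to j}(\sigma^x)$. Each term is odd in $x$ and depends on $x$ only in a ball of fixed radius. So the sum has second moment $\tilde O(1)$. The same holds with $a$ in place of $b$. Hence $\mathcal K$ contributes $o(1)$ between the transformed singular vectors, and $\|PB_w^{R_0}P\|_+\le7M\lambda+o(1)\le1/8$.

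(b) Put $B=B_{w(\bar u^k)}$. We first show that for local $f,f'$ there is $C$ such that, for each $r$ and all large $k$, w.h.p.
$$n^{-1}|\langle f,B^rf'\rangle|\le C\gamma^{2r}. \tag{9}$$
As $n\to\infty$ and then $k\to\infty$, the normalized inner product tends to
$$d^{r+1}\,\mathbb E\Big[f(e_r)f'(e_0)\prod_{j=1}^rw_{e_j}\Big].$$
Here $e_0,\dots,e_r$ is a path with independent Galton–Watson trees attached to its vertices. The product vanishes if an internal vertex is pinned. Otherwise it is the derivative of $u_{e_r}$ with respect to $u_{e_0}$. In the variables $y_j=\tanh u_{e_j}$, the recursion along the path is
$$y_j=\tau_j\hat t\,\frac{y_{j-1}+s_j}{1+s_jy_{j-1}},$$
where $s_j\in(-1,1)$ depends only on a side tree.

Condition on everything except those path signs $\tau_j$, $0<j<r$, on which $f$ and $f'$ do not depend. There are $r-O(1)$ of them. For $\psi=\sum a_ly^l$ analytic on the unit disc, use the Dirichlet seminorm $(\sum l|a_l|^2)^{1/2}$. It has three properties:

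* It is invariant under automorphisms of the disc.
* It does not increase under $\psi\mapsto\psi(\pm\hat t\,\cdot)$.
* The map $\psi\mapsto\mathbb E_\tau\psi(\tau\hat t\,\cdot)$ contracts it by a factor $t^2$, because $|\mathbb E(\tau\hat t)^l|\le t^2$ for every $l\ge1$.

So the conditional mean of $u_{e_r}$, as a function of $y_0$, has seminorm $O(t^{2r})$. Its derivative on $[-t,t]$ is then $O(t^{2r})$. This proves (9).

Now use block length $R=R_0$. Choose one local weight $w$ such that, for every large $k$, w.h.p. $\|w(\bar u^k)-w\|_1\le\eta_Rn$. By Proposition 7, Lemma 5(a,b) and (4), we have $B^R=A+\mathcal K$ with $\|A^j\|_-\le\rho^{jR}$. The local kernel $\mathcal K$ does not depend on $k$. Splitting at the first and last occurrence of $\mathcal K$ gives
$$B^{jR}=A^j+\sum_{a+b=j-1}A^a\mathcal KA^b+\sum_{a+b+s=j-2}A^a\mathcal KB^{sR}\mathcal KA^b .$$
We have $\|\mathcal K\|_+\le C$, and (9) gives $\|\mathcal KB^{sR}\mathcal K\|_+\le C\rho^{sR}$. So for fixed $j$ and large $k$, w.h.p. $\|B^{jR}\|_-\le Cj^2\rho^{jR}$, where $C$ is independent of $j$ and $k$.

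At block length $jR$, the norm that defines stability is therefore at most
$$(M_0\kappa^{jR+1})^2\,Cj^2\rho^{jR}=C'j^2(\kappa^6\gamma)^{jR}.$$
This is below $1/8$ for large $j$. ∎

Put $\Pi_{r,s}=B_{w(u^{r-1})}\cdots B_{w(u^s)}$. Given constants $C_2,k_0,\delta$ and $\theta<1$, call $(\sigma,x,S)$ **good** if the following holds. Whenever $h_i=x_i\cdot\infty$ on $S$ and $|h_i|\le\delta$ elsewhere,
$$\|\Pi_{r,s}\|\le C_2g_{\max}\theta^{r-s},\qquad\|u^r-\bar u^r\|\le C_2g_{\max}\theta^r\sqrt n\qquad(r\ge s\ge k_0). \tag{10}$$

**Proposition 10.** These constants and $c_1>0$ can be chosen, depending only on $d$ and $\gamma$, so that w.h.p. $G$ has the following property. Let $(\sigma,x)$ be planted with $\tanh\beta\le t$. Let $U\subseteq V$ have size at least $(1-\delta)n$, and let $S$ be an independent uniform subset of $U$ of any given size. Then $(\sigma,x,S)$ is bad with probability at most $e^{-c_1n}$.

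*Proof.* Fix $(\beta_0,p_0)$ and take $R$ from Lemma 9(b). Choose $\varepsilon$ small and then $k$ large. Let $\mathcal T$ be the set of $(\tau,S)$ such that $w(\bar u^k)$ is $R$-stable and $u^k,u^{k+1},\bar u^{k+1}$ are within $\varepsilon n$ of $\bar u^k$ in $\ell_1$. W.h.p. over $G$, we have $\mathbb P_{\beta_0,p_0}(\mathcal T\mid G)\ge1/2$.

Take a point of $\mathcal T$, with vectors $u^*=\bar u^k$ and $w^*=w(\bar u^k)$. Change at most $\delta'n$ coordinates of $(\tau,S)$, and change $\beta_0$ and each finite field by at most $\delta'$. We show that the result is good if $\delta'$ is small in terms of $\varepsilon$ and $k$.

By iterating (3), the four new vectors at times $k$ and $k+1$ are within $2\varepsilon n$ of $u^*$. The new weights satisfy
$$\|w(a)-w^*\|_1\le\varepsilon n+C\sqrt{n\|a-u^*\|_1}$$
for every message vector $a$ with entries bounded by $\operatorname{artanh}t$. So there is $\varepsilon_0$, independent of small $\varepsilon$, such that $\|w(a)-w^*\|_1\le\eta_Rn$ on the convex set $\mathcal O$ of such vectors with $\|a-u^*\|_1\le\varepsilon_0n$. Averaging along a segment gives $\Phi(a)-\Phi(a')=B_w(a-a')$ for $a,a'\in\mathcal O$, with $\|w-w^*\|_1\le\eta_Rn$.

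Let $(a^r)$ be either trajectory. If $a^k,\dots,a^r\in\mathcal O$, then Lemma 5(c) and (3) give
$$\|a^{r+1}-a^r\|_1\le\|g^{1/2}\mathbf 1\|\cdot C2^{-(r-k)/R}\|g^{1/2}(a^{k+1}-a^k)\|\le C\varepsilon^{1/4}2^{-(r-k)/R}n .$$
For small $\varepsilon$, induction keeps both trajectories in $\mathcal O$ forever. Lemma 5(c) now gives (10).

By concentration in product spaces, a sample from $\mathbb P_{\beta_0,p_0}$ is within Hamming distance $\delta'n/2$ of $\mathcal T$, except with exponentially small probability. Suppose that $(\beta,|S|/n)$ is close enough to $(\beta_0,p_0)$ and $|U|/n$ is close enough to 1. Then the law in the statement can be coupled to that sample within distance $\delta'n/2$, again with exponentially small failure probability. Finally, cover $[0,\operatorname{artanh}t]\times[0,1]$ by finitely many such neighbourhoods and take the worst constants. ∎

## 6. Proof of Theorem 2

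Decrease $\delta$ so that $\delta\le\min(1,c_1/16)$. Increase $\theta<1$ so that $\theta\ge\max(2^{-1/R_0},\kappa^2\gamma^2)$. By (G1), choose $\alpha_0\in(0,1)$ so that sets of at most $\alpha_0n$ vertices span at most $\eta_{R_0}n/2$ edges.

Fix a small $\varepsilon>0$, and let $U=\{v:\deg v\le\Delta_0\}$. Reveal the vertices of $U$ and their spins in uniformly random order. Stop at the step $j_1$ when $\lfloor\alpha n\rfloor$ vertices of $U$ remain. The constants $\Delta_0$ and $\alpha$ are chosen in §6.1.

A *state* is $\omega=(S,x_S)$, where $S$ is the revealed set. It is *late* if $|V\setminus S|\le\alpha_0n$. Constants below may depend on $\varepsilon$, but $c_1,\delta,\theta,\alpha_0$ do not.

### 6.1 The final state

Holley–Stroock comparison with a product measure shows that an Ising model on $A$, with arbitrary fields, satisfies
$$\operatorname{Ent}f\le e^{2\beta e(A)}\sum_{i\in A}\mathbb E\operatorname{Ent}_if. \tag{11}$$
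Here $\operatorname{Ent}_i$ conditions on all spins except $x_i$. The same inequality holds for variance.

By Lemma 3(a), every connected $A$ has
$$\operatorname{vol}A:=\sum_{v\in A}(1+\deg v)\le C_3|A|+\frac{\varepsilon\log n}{2+2\beta}.$$
Put $q=e^{-(2+2\beta)C_3}$ and $\alpha=q\alpha_0/2$. Choose $\Delta_0\ge\log(1/q)$ so large that $|V\setminus U|\le\min(\delta,\alpha_0/2)n$.

Start from any state that is not late. The final unrevealed set contains a given $A$ with probability at most $q^{|A\cap U|}\le q^{|A|}e^{\operatorname{vol}A}$. Considering the cluster of $v$ in site percolation at density $1/2$ shows that $\sum_Ae^{-\operatorname{vol}A}\le1$, where the sum is over connected $A\ni v$. Hence the expected constant in (11) for the final component of $v$ is at most
$$\sum_{A\ni v\text{ connected}}e^{(1+2\beta)\operatorname{vol}A}q^{|A|}\le n^\varepsilon.$$
Tensorizing over components gives, for any fields and any state that is not late,
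$$\mathbb E[\operatorname{Ent}_{\omega_{j_1}}f\mid\omega]\le n^\varepsilon\sum_{i\notin S}\mathbb E_\omega\operatorname{Ent}_if, \tag{12}$$
and the same inequality for variance.

### 6.2 Safe states

Given $G$, the planted law of $\sigma$ has density $\Lambda=\mathbb E_x\prod_{ij\in E}(1+\hat t\sigma_{ij}x_ix_j)$ with respect to the uniform law. In the multigraph model with $m\sim dn/2$ edges, $\mathbb E\Lambda=1$ and
$$\mathbb E\Lambda^2=\mathbb E_x\Big(1+\hat t^2\big(\tfrac1n\textstyle\sum_ix_i\big)^2\Big)^m\le(1-2mt^2/n)^{-1/2}=O(1).$$
The Paley–Zygmund inequality and bounded differences for $\log\Lambda$ give $\Lambda\ge e^{-o(n)}$ w.h.p.

Now take $x\sim\mu$. By Proposition 10 and Markov's inequality, w.h.p. over $(G,\sigma)$ the probability that $(\sigma,x,S)$ is bad at some step is at most $e^{-c_1n/2}$.

Call a state *safe* if the conditional probability of being bad at this or a later step is at most $e^{-c_1n/4}$. At each step, the state is unsafe with probability at most $e^{-c_1n/4}$.

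### 6.3 Covariance in terms of a slowly varying function

Fix $y$ with $\|y\|_\infty\le\delta$. In §6.3 and §6.4, spins have law $\pi\propto e^{\langle y,x\rangle}\mu$. Put $\chi_\omega=\|\operatorname{Cov}_{\pi_\omega}(x_U)\|$. Call $\omega$ *nice* if $\pi_\omega\{x:(\sigma,x,S)\text{ is bad}\}\le n^{-10}$. Write $x^l$ for $x$ with spin $l$ flipped.

**Lemma 11.** There are $a=a(d,\gamma)>0$ and $\chi_*=o(\log n)$, independent of $y$, with the following properties. Late states have $\chi_\omega\le\chi_*$. For each nice state there is a function $f$ with
$$f^2\le n^{1-a},\qquad\mathbb E_\omega\sum_{l\notin S}(f(x)-f(x^l))^2\le n^{-a},\qquad\chi_\omega\le\chi_*-1+\operatorname{Var}_\omega f .$$

*Proof.* For arbitrary fields,
$$|\operatorname{Cov}(x_i,x_j)|\le\sum t^{\text{length}}, \tag{13}$$
where the sum is over self-avoiding paths from $i$ to $j$ through unpinned vertices. Indeed, Weitz's recursion [We] reads $\operatorname{artanh}\mathbb Ex_i=h_i+\sum_{l\sim i}F_{li}(\operatorname{artanh}\mathbb E^{(l)}x_l)$. Here $\mathbb E^{(l)}$ refers to $G-i$ with the fields of the other neighbours of $i$ shifted by $\pm\beta$. Differentiate in $h_j$ and induct.

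For $|A|\le\alpha_0n$, let $T_{A,r}$ be $t^r$ times the matrix counting nonbacktracking walks of length $r$ between vertices inside $A$. The zero weight is stable, so Lemma 5(c) gives
$$\|(T_{A,r})_{U\times U}\|\le C\Delta_0g_{\max}\theta^r,\qquad\|T_{A,r}\|=\tilde O(\theta^r). \tag{14}$$
Together, (13) and (14) settle late states.

Now let $\omega$ be nice, and put $k=k_*$. Define
$$m_i(x)=\mathbb E_\omega[x_i\mid x_{V\setminus N_k(i)}],\qquad K_{ij}(x)=\operatorname{Cov}_\omega(x_i,x_j\mid x_{V\setminus N_k(i)})=\frac{\partial m_i}{\partial h_j}.$$
Let $A$ be the union of the balls $N_{k+1}(i)$ that are not trees, so $|A|\le\sqrt n$. Call $i$ a *tree row* if $N_{k+1}(i)$ is a tree. We prove three estimates for good $x$. By (10), $\|\Pi_{r,s}\|=\tilde O(\theta^{r-s})$ also when $s<k_0$, since each of the first $k_0$ factors has norm $\tilde O(1)$.

*(i) $\|K_{U\times U}\|\le Cg_{\max}$.* On tree rows, differentiate (8), using
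$$\frac{\partial u^k}{\partial h}=\sum_{s<k}\Pi_{k,s+1}\operatorname{diag}(w(u^s))\,\mathsf J,\qquad(\mathsf Jv)_{i\to j}=v_i.$$
Restricted to $U$, both $\mathsf J$ and summation over incoming edges have norm at most $\sqrt{\Delta_0}$. So (10) gives the bound, and the terms with $s<k_0$ contribute $o(1)$. On the other rows use (13) and (14).

*(ii) The matrix $(m_i(x)-m_i(x^l))_{i\in V,\,l\notin S}$ has norm $\tilde O(\theta^k)$.* On rows that are not tree rows, (13) bounds its entries by those of $C\sum_{r>k}T_{A,r}$.

For tree rows, let $Y^r_{e,l}=u^r_e(x)-u^r_e(x^l)$. By (G3) and the proof of Lemma 4, for $r\le k$ at most $r+2$ nonbacktracking walks with $r+1$ edges start at $l$ and end with $e$. So the entries of $HY^{r-1}$ are $\tilde O(t^r)$, and they vanish unless the tail of $e$ lies in $N_r(l)$. Taylor's formula gives
$$Y^r=B_{w(u^{r-1})}Y^{r-1}+\Omega^r,$$
where $\Omega^r$ has entries $\tilde O(t^{2r})$ on the same support. The absolute row and column sums of $\Omega^r$ are $\tilde O((\kappa^2dt^2)^r)$, so $\|\Omega^r\|=\tilde O(\theta^r)$. Since $\|Y^0\|=\tilde O(1)$, summing the recursion gives $\|Y^k\|=\tilde O(\theta^k)$. The last step, from $u^k$ to $m$ in (8), is handled by the same Taylor estimate.

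*(iii) $\|m-\bar m\|^2\le\tilde O(\theta^{2k}n)+4\sqrt n$.* Here $\bar m_i=\tanh(h_i+\sum_j\bar u^k_{j\to i})$, which is constant given $\omega$. This is immediate from (8) and (10).

Let $v$ be a top unit eigenvector of $\operatorname{Cov}_\omega(x_U)$. The law of total covariance gives $\operatorname{Cov}_\omega(x)=\mathbb E_\omega K+\operatorname{Cov}_\omega(m,x)$. Since $\|K\|\le n$ always and $\omega$ is nice, (i) yields
$$\chi_\omega\le Cg_{\max}+\sqrt{\chi_\omega\operatorname{Var}_\omega\langle v,m\rangle},\qquad\text{so}\qquad\chi_\omega\le2Cg_{\max}+\operatorname{Var}_\omega\langle v,m\rangle .$$
Let $f$ be $\langle v,m-\bar m\rangle$ clipped at $\pm n^{(1-a)/2}$. Note that $\theta^k$ is at most a fixed negative power of $n$. For small $a$, (iii) shows that clipping affects only bad $x$, so it changes the variance by $o(1)$. Clipping does not increase differences, so (ii) gives the gradient bound. ∎

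### 6.4 The covariance bound at safe states

Each unrevealed spin of $U$ has variance bounded below by a constant. So for the next state $\omega'$,
$$\operatorname{Var}_\omega f-\mathbb E\operatorname{Var}_{\omega'}f=\frac1{|U\setminus S|}\sum_{i\in U\setminus S}\frac{\operatorname{Cov}_\omega(f,x_i)^2}{\operatorname{Var}_\omega x_i}\le\frac{C_4\chi_\omega}n\operatorname{Var}_\omega f. \tag{15}$$
Put $A_j=(1-C_4\chi_*/n)^{j-j_1}=n^{o(1)}$. For a state at step $j$, define
$$X_\omega=\max_{|f|\le1}\Big(\operatorname{Var}_\omega f-A_j\,\mathbb E[\operatorname{Var}_{\omega_{j_1}}f\mid\omega]\Big)\in[0,1].$$
This vanishes at the final step. We may assume $\varepsilon<a$. Lemma 11 and (12) show that every nice state satisfies
$$\chi_\omega\le\chi_*+n^{1-a}X_\omega. \tag{16}$$
Insert (16) into (15), use $\operatorname{Var}_\omega f\le1$, and maximize over $f$. At nice states this gives
$$(1-C_4\chi_*/n)X_\omega\le\mathbb EX_{\omega'}+C_4n^{-a}X_\omega.$$
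Thus $X_\omega\le(1+o(1))\mathbb EX_{\omega'}$. Iterating until the first state that is not nice,
$$X_\omega\le e^{o(n)}\,\mathbb P(\text{some state from now on is not nice}\mid\omega).$$

Suppose $\omega$ is safe. Since $\pi_\omega\le e^{2\delta n}\mu_\omega$, the state is nice, and the last probability is at most $n^{11}e^{-c_1n/8}$. By (16), **every safe state has $\chi_\omega\le\chi_*+1$ for all $\|y\|_\infty\le\delta$.**

### 6.5 Entropy

Put $\chi=\max(\chi_*+1,2/\delta)$. At a safe state, integrating the covariance bound twice gives
$$\log\mathbb E_{\mu_\omega}e^{\langle y,x-\mathbb E_{\mu_\omega}x\rangle}\le\chi\|y\|^2/2$$
for all $y$ supported on $U$ with $\|y\|_\infty\le\delta$. Let $z=\mathbb E_{\nu_\omega}x_U-\mathbb E_{\mu_\omega}x_U$. Taking $y=z/\chi$ in the Gibbs variational inequality gives $\|z\|^2\le2\chi D(\nu_\omega\|\mu_\omega)$. At every state, the relative entropy between the two marginals at $i\in U\setminus S$ is at most $Cz_i^2$.

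Run the revealing process with $x\sim\nu$, and put $D_j=\mathbb ED(\nu_{\omega_j}\|\mu_{\omega_j})$. The chain rule and §6.2 give
$$D_j-D_{j+1}\le\frac{C\chi}nD_j+C\|\nu/\mu\|_\infty e^{-c_1n/4}.$$
By (12), $D_{j_1}\le n^\varepsilon\mathcal I(\nu)$. Since $\chi=o(\log n)$ and $\varepsilon$ is arbitrary, (1) follows with $c=c_1/5$.

Let $\mathsf P$ be the Glauber kernel. Convexity and the chain rule give
$$D(\nu\mathsf P\|\mu)\le D(\nu\|\mu)-\mathcal I(\nu)/n. \tag{17}$$
Also $\|\nu/\mu\|_\infty$ does not increase under $\mathsf P$. By (1) and (17), a start with density at most $e^{cn/2}$ reaches relative entropy $o(1)$ in $O(n^{1+\varepsilon}\log n)$ steps.

If $D(\nu\|\mu)=o(n)$, then $\nu\{\nu/\mu>e^{cn/3}\}=o(1)$. Conditioning on the complement of this event proves (a). For (b), use increments of size at most $c/4d$, and note that $\mu_{\beta'}/\mu_{\beta''}\le e^{2|\beta'-\beta''||E|}$. The total variation errors of the finitely many stages add. ∎

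## 7. At large degree, zero-field BP has only the trivial fixed point

We first need a statement about the Thouless–Anderson–Palmer equations. For $m\in[-1,1]^n$ put $q(m)=\|m\|^2/n$ and
$$\Psi_\gamma(W,m)=\big\|m-\tanh\big(Wm-\gamma^2(1-q(m))m\big)\big\|^2 .$$

**Lemma 12.** Let $0\le\gamma<1$ and $q_0>0$. Let $W$ be a GOE matrix with off-diagonal variance $\gamma^2/n$. There is $\varepsilon>0$ such that w.h.p. $\Psi_\gamma(W,m)\ge\varepsilon n$ whenever $q(m)\ge q_0$.

*Proof.* The case $\gamma=0$ is trivial. In this proof write $m=\tanh z$. Recall that w.h.p. $\|W\|\le2\gamma+o(1)$.

Suppose $m'$ violates the conclusion, and put $z_0=Wm'-\gamma^2(1-q(m'))m'$. Then $\|z_0\|\le4\sqrt n$. At $z=z_0$ we have $q(m)\ge q_0/2$, and the residual $\|z+\gamma^2(1-q(m))m-Wm\|$ is $O(\sqrt{\varepsilon n})$. The pair $(q(m),\langle m,Wm\rangle/2\|m\|^2)$ lies within $o(1)$ of $[q_0/2,1]\times[-\gamma,\gamma]$. By compactness, it suffices to fix $(q,a)$ in this rectangle and exclude points $z_0$ with sufficiently small residual whose pair is sufficiently close to $(q,a)$.

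Put $b=1-q$, $\vartheta=a-\gamma^2b$ and $y=z+\gamma^2bm$. Let $\varphi_s$ be the density of $N(0,s^2I)$. For $0<s\le\varepsilon_1$, define
$$\mathcal R=\big\{z:\|z\|\le5\sqrt n,\ |q(m)-q|\le\varepsilon_1,\ |\langle m,y\rangle/n-2qa|\le\varepsilon_1\big\},\qquad \mathcal Z=\int_{\mathcal R}\varphi_s(y-Wm)\,dz .$$

**Upper bound.** The vector $Wm$ has covariance $\gamma^2(\|m\|^2I+mm^\top)/n$. On $\mathcal R$ we have $\|y\|^2=\|z-\vartheta m\|^2+3qa^2n+O(\varepsilon_1n)$. Hence
$$\mathbb E\varphi_s(y-Wm)=\varphi_{\gamma\sqrt q}(z-\vartheta m)\exp\big(-na^2/2\gamma^2+O(\varepsilon_1n)\big).$$
Since $\vartheta<1$, we may change variables to $z-\vartheta m$. Put $v_i=1-m_i^2$ and $L(r)=-\log(1-r)-r$. Using $a^2/2\gamma^2=\gamma^2b^2/2+b\vartheta+\vartheta^2/2\gamma^2$, we get
$$\mathbb E\mathcal Z\le e^{-n\gamma^2b^2/2+O(\varepsilon_1n)}\;\mathbb E\Big[\exp\Big(\sum_iL(\vartheta v_i)-\frac{n\vartheta^2}{2\gamma^2}\Big);\ z\in\mathcal R\Big],$$
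where on the right $z-\vartheta m\sim N(0,\gamma^2qI)$. The last expectation is exponentially small in each of three cases.

* If $\vartheta<0$, then $L(\vartheta v_i)\le\vartheta^2/2$, and $\gamma<1$.
* If $\vartheta>0$, then $L(\vartheta v_i)\le\vartheta^2v_i/(2(1-\vartheta))$, and $1-\vartheta\ge1-\gamma+\gamma^2b>\gamma^2b$.
* If $\vartheta=0$, then $\mathbb Em_i^2\le\gamma^2q<q$, so $\mathcal R$ is exponentially unlikely.

Thus $\mathbb E\mathcal Z\le\exp(-n\gamma^2b^2/2-c_2n)$, with $c_2>0$ independent of small $\varepsilon_1$ and $s$.

**A determinant bound.** For diagonal $0\preceq\mathsf V\preceq I$, put $b'=\operatorname{tr}\mathsf V/n$ and $A=I+(\gamma^2b'-W)\mathsf V$. We claim that for small $\varepsilon_2$, w.h.p. all such $\mathsf V$ satisfy
$$\frac1{2n}\log\det(A^\top A+\varepsilon_2)\le\gamma^2b'^2/2+\varepsilon_1. \tag{18}$$
The left side is $O((\varepsilon_2n)^{-1/2})$-Lipschitz in $W$ for the Frobenius norm, so it concentrates at speed $n^2$. By a sup-norm net, it suffices to treat deterministic sequences $\mathsf V$. We may assume that their empirical laws converge.

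By Voiculescu's asymptotic freeness theorem [VDN], $(W,\mathsf V)$ converges to a free pair $(\mathsf w,\mathsf v)$ with $\mathsf w$ semicircular. In the Fock representation, $\mathsf w=\ell+\ell^*$ with $\|\ell\|=\gamma$ and $\ell^*\mathsf v\ell=\gamma^2b'$. The normalized trace $\mathrm{Tr}$ is the vacuum state, and $\ell^*$ kills every function of $\mathsf v$ applied to the vacuum. For $0\le r\le1$,
$$A_r:=1-r\mathsf{wv}+r^2\gamma^2b'\mathsf v=(1-r\ell^*\mathsf v)(1-r\ell\mathsf v).$$
The Neumann series gives $\|A_r^{-1}\|\le(1-\gamma)^{-2}$, $\mathrm{Tr}A_r^{-1}=1$ and $\mathrm{Tr}(A_r^{-1}\mathsf v)=b'$. Since $r\,\partial_rA_r=A_r-1+r^2\gamma^2b'\mathsf v$, we obtain $\partial_r\mathrm{Tr}\log|A_r|=r\gamma^2b'^2$. Integrating over $r$ and using the bound on $A_1^{-1}$ proves (18).

**Lower bound.** Given $z_0$, take $\mathsf V=\operatorname{diag}(\operatorname{sech}^2z_0)$ and $K=(A^\top A+\varepsilon_2)^{-1/2}$. Put $z=z_0+sK\xi$ with $\xi$ standard Gaussian. With probability at least $1/2$, we have $\|\xi\|\le2\sqrt n$ and $\sum_i(K\xi)_i^4\le Cn/\varepsilon_2^2$.

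Choose $s$ small. Then take the residual of $z_0$ and the distance of its pair from $(q,a)$ smaller still. Since $\|AK\|\le1$, Taylor's formula shows that on this event $z\in\mathcal R$ and $\|y-Wm\|\le s(\|\xi\|+\varepsilon_1\sqrt n)$. Therefore, by (18),
$$\mathcal Z\ge\tfrac12e^{-3\varepsilon_1n}\det K\ge\exp(-n\gamma^2b^2/2-O(\varepsilon_1n)).$$
For small $\varepsilon_1$, Markov's inequality and the upper bound exclude this w.h.p. ∎

**Proposition 13.** Let $d\ge d_0(\gamma)$ and $h=0$, and let the signs be uniform. W.h.p. every $u\in[-\beta,\beta]^{\vec E}$ satisfies
$$\|u\|_1/n\le C(d,\gamma)\big(\|u-\Phi(u)\|_1/n\big)^{1/4}.$$

*Proof.* Put $\xi=u-\Phi(u)$. We may assume $\|\xi\|_1\le e^{-d}n$, since otherwise the claim is trivial. Until the last sentence of the proof, constants do not depend on $d$.

Put $\hat\gamma=\hat t\sqrt d$ and $T_{ij}=\hat t\sigma_{ij}\mathbf 1_{ij\in E}$. Let $z_i=\sum_lu_{l\to i}$ and $m=\tanh z$. We have $u_{l\to i}=F_{li}(z_l-u_{i\to l})+\xi_{l\to i}$. Write $\bar\xi_{il}=|\xi_{i\to l}|+|\xi_{l\to i}|$. The two equations on an edge first give $|u_{i\to l}|\le C\hat t(|m_i|+|m_l|)+C\bar\xi_{il}$. Substituting twice then gives
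$$z_i=(Tm)_i-\hat t^2m_i\sum_{l\sim i}(1-m_l^2)+O\Big(\sum_{l\sim i}\big[\hat t^3(|m_i|+|m_l|)+\bar\xi_{il}\big]\Big). \tag{19}$$

**Step 1: for any fixed $q_0>0$ and large $d$, $q(m)\le q_0$.** Bernstein's inequality and a union bound over vertices of the cube give, w.h.p.,
$$\max_{v\in[0,1]^n}\sum_i\Big|\sum_{l\sim i}v_l-\frac dn\sum_lv_l\Big|\le C\sqrt d\,n.$$
So (19) implies $\Psi_{\hat\gamma}(T,m)\le Cn/\sqrt d$.

Suppose $q(m)>q_0$. Independent unbiased rounding to a grid of small mesh $\varepsilon_3$ gives a grid point $m'$ with $\|T(m-m')\|^2\le\varepsilon_3^2\|T\|_F^2\le\varepsilon_3^2n$. This point has $q(m')\ge q_0/2$ and $\Psi_{\hat\gamma}(T,m')\le C(\varepsilon_3^2+d^{-1/2})n$.

Consider the soft minimum $\mathcal F(T)=-s^{-1}\log\sum_{m'}e^{-s\Psi_{\hat\gamma}(T,m')}$ over grid points with $q(m')\ge q_0/2$. It is within $O(ns^{-1}\log(1/\varepsilon_3))$ of the minimum. Its first three derivatives in each matrix entry are $O_s(1)$.

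The off-diagonal entries of $T$ have mean 0, variance $\hat\gamma^2/n$, and third absolute moment at most $1/(n\sqrt d)$. Lindeberg replacement gives $|\mathbb E\mathcal F(T)-\mathbb E\mathcal F(W)|\le C_sn/\sqrt d+o(n)$. By Efron–Stein, both variances are $O_s(n)$. Choosing $\varepsilon_3$, then $s$, then $d$ contradicts Lemma 12. The constant in that lemma is uniform over $\hat\gamma\in[0,\gamma]$, by compactness and Lipschitz continuity in $\hat\gamma$.

**Step 2: $q(m)\le e^{-cd}$.** Fix a small $\varepsilon=\varepsilon(\gamma)$, and let $V_0$ be the set of vertices with degree in $[(1-\varepsilon)d,(1+\varepsilon)d]$. W.h.p. $\sum_{i\notin V_0}(1+\deg i)^2\le e^{-cd}n$.

We use one known spectral bound. W.h.p. the signed adjacency matrix, restricted to vertices of degree at most $(1+\varepsilon)d$, has norm at most $2(1+\varepsilon)\sqrt d$. This is stated in [LMRW, §3.5] as a consequence of [SM].

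Multiply (19) by $m_i$, sum over $i$, and use $m_iz_i\ge m_i^2$. For large $d$ we obtain
$$\big((1-\hat\gamma)^2-C\varepsilon\big)\|m\|^2\le2\hat t^2\sum_{il\in E}m_i^2m_l^2+Ce^{-cd}n .$$
Take $q_0=\varepsilon^3/10$ in Step 1. The set $A=\{i:m_i^2>\varepsilon\}$ then has size at most $\varepsilon^2n/10$. By (G2), $\hat t^2e(A)\le\varepsilon^2|A|\le\varepsilon\|m\|^2$. Every other edge has $m_i^2m_l^2\le\varepsilon(m_i^2+m_l^2)$. So the right side is at most $C\varepsilon\|m\|^2+Ce^{-cd}n$. This proves the claim, with a smaller $c=c(\gamma)$.

**Step 3: conclusion.** The bound on $|u_{i\to l}|$ and the degree tail now give $\|Hu\|_1\le e^{-c'd}n$. Write $\Phi(u)=B_wu$, where $w$ is the average of $w(su)$ over $0\le s\le1$. Then $\|w-\hat t\sigma\|_1\le Ce^{-c'd}n$.

For large $d$ this is less than $\eta_{R_0}n$, because $\eta_{R_0}\ge\exp(-C_\gamma\log^2d)$. Lemmas 9(a) and 5(c) therefore apply to $u=B_wu+\xi$. They give $u=\sum_{r\ge0}B_w^r\xi$ and $\|g^{-1/2}u\|\le C(d,\gamma)\|g^{1/2}\xi\|$, and (3) finishes the proof. ∎

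## 8. Proof of Theorem 1

**Lemma 14.** Let $d\ge d_0(\gamma)$. W.h.p., every sequence of laws with $\mathcal I(\nu)=o(n)$ has $D(\nu\|\mu)=o(n)$.

*Proof.* Apply (11) conditionally on the spins outside a set $A$. It bounds the expected conditional relative entropy on $A$ by $e^{2\beta e(A)}$ times the part of $\mathcal I(\nu)$ coming from $A$. Ball sizes are tight. So for fixed $r$ and all but $o(n)$ vertices $v$, we have the following *local Gibbs property*: for every $A\subseteq N_r(v)$, the conditional laws of $x_A$ given $x_{V\setminus A}$ under $\nu$ and $\mu$ are at $\nu$-expected total variation distance $o(1)$.

**Local marginals.** For $e=(i\to j)$, let $A_r$ be the ball of radius $r$ about $i$ in $G-j$. The variables $\mathbb E_\nu[x_i\mid x_{V\setminus A_r}]$ form a reverse martingale, so their expected squared increments sum to at most 1.

For all but $o(n)$ edges, the local Gibbs property identifies these variables, up to $o(1)$ in $L^2(\nu)$, with $\tanh(\beta\sigma_ex_j+(Hu^r)_e)$. Given $x_j$, the message $u_e^{r+1}$ is a Lipschitz function of this quantity. Hence, for each fixed $k$,
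$$\sum_{r=1}^k\mathbb E_\nu\|\Phi(u^r)-u^r\|^2\le Cn+o(n),$$
with $C$ independent of $k$. By Proposition 13, some $r\le k$ has $\mathbb E_\nu\|u^r\|_1\le Ck^{-1/8}n$.

Fix $\ell$. If $N_{\ell+r+1}(v)$ is a tree, the $\mu$-law of the spins in $N_\ell(v)$, given those outside $N_{\ell+r}(v)$, is the Ising model on $N_\ell(v)$ with the incoming messages $u^r$ as boundary fields. Since $k$ is arbitrary, we conclude the following. For all but $o(n)$ vertices $v$, the marginal of $\nu$ on $N_\ell(v)$ is within $o(1)$ of the zero-field, free-boundary Ising law on that ball. This also applies to $\mu$, since $\mathcal I(\mu)=0$. In particular, the mean energies of $\nu$ and $\mu$ differ by $o(n)$.

**Entropy.** Write $\mathsf H$ for Shannon entropy. Order $V$ uniformly at random, and let $S_v$ be the set of predecessors of $v$. Then $\mathsf H(\nu)=\sum_v\mathbb E\,\mathsf H_\nu(x_v\mid x_{S_v})$. With $A=N_{\ell-1}(v)$,
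$$\mathsf H_\nu(x_v\mid x_{S_v\cap A},x_{V\setminus A})\le\mathsf H_\nu(x_v\mid x_{S_v})\le\mathsf H_\nu(x_v\mid x_{S_v\cap A}).$$
By the local Gibbs property and the local marginals, for all but $o(n)$ vertices the outer terms are within $o(1)$ of their values under the free-boundary law on $N_\ell(v)$. By Lemma 8, those two values differ by at most $t^{2\ell}|N_\ell(v)\setminus A|$. Summed over $v$, this is $(\gamma^{2\ell}+o(1))n$.

The same two bounds enclose $\mathsf H(\mu)$. Letting $\ell\to\infty$ gives $\mathsf H(\nu)=\mathsf H(\mu)+o(n)$. Equality of energies and entropies up to $o(n)$ gives $D(\nu\|\mu)=o(n)$. ∎

From any initial configuration, the relative entropy is $O(n)$. By (17), at some time before $n\log n$ the law of the chain has $\mathcal I=O(n/\log n)$. By Lemma 14, its relative entropy is $o(n)$ from then on, uniformly in the initial configuration. Theorem 2(a) completes the proof of Theorem 1. ∎

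Large degree was used only in Proposition 13. Worst-start mixing in $n^{1+o(1)}$ steps therefore holds at every $(d,\beta)$ with $d\tanh^2\beta<1$ for which the conclusion of that proposition holds.
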